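\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension-free higher integrability]{Dimension-free higher integrability for quasiconformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gehring conjectured that $K$-quasiconformal maps in $\rn$ belong to $W^{1,p}_{loc}$ for $p<n/(1-K^{-1/(n-1)})$. We prove this for $p<n/(1-K^{-C/(n-1)})$, where $C$ is an absolute constant. We do not reach $C=1$, but the result settles how the exponent depends on dimension: it is of order $n^2/\log K$ for $K\le e^n$, and the Jacobian of a map with linear dilatation $H$ is locally integrable to a power greater than one that depends only on $H$. For small distortion, we obtain an estimate on balls from determinant identities and iterate it along the heat martingale.
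\end{abstract}
\maketitle

\section{Preliminaries}

For an $n\times n$ matrix $A$, $n\ge2$, let $|A|$ and $\ell(A)$ be its largest and smallest singular values. A homeomorphism $f\in W^{1,n}_{loc}(G,\rn)$ of a domain $G\subset\rn$ is $K$-quasiconformal if its Jacobian $J=\det Df$ satisfies
$$
K^{-1}|Df|^n\le J\le K\,\ell(Df)^n\quad\text{a.e.}
$$
The best constant in the left inequality alone is the outer dilatation $K_O$. The linear dilatation is $H=\operatorname{ess\,sup}|Df|/\ell(Df)$; one can always take $K=H^{n-1}$. Throughout, $K>1$ and
$$
\kappa=\frac{\log K}{n-1},\qquad j=J^{1/n},
$$
so the singular values of $Df$ lie between $e^{-\kappa}j$ and $e^\kappa j$. We use the basic theory in~\cite{va} freely: $J>0$ a.e., the change of variables formula holds, $f^{-1}$ is $K$-quasiconformal, and $f$ changes moduli of curve families by a factor of at most $K$.

We write $\av gE$ for the mean of $g$ over a ball or sphere $E$, and $B_r=B(0,r)$. For a bounded function $g$ on $\rn$ and $z=(y,t)\in\mathbb R^{n+1}_+$, the heat extension of $g$ is
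$$
g(z)=(4\pi t)^{-n/2}\int_{\rn}g(x)\,e^{-|x-y|^2/4t}\,dx.
$$
The positive constants $c,C,C_1,\dots$ and those implied by $O(\cdot)$ are absolute, unless stated otherwise.

Let $p(n,K)$ be the supremum of those $p$ for which all $K$-quasiconformal maps in dimension $n$ lie in $W^{1,p}_{loc}$. Gehring~\cite{ge} proved that $p(n,K)>n$. The radial stretch $x|x|^{\alpha-1}$ with $\alpha=e^{-\kappa}$ gives
\begin{equation}\label{upper}
p(n,K)\le\frac n{1-K^{-1/(n-1)}},
\end{equation}
and Gehring's conjecture asserts equality (see also~\cite{op}). Astala~\cite{as} proved it for $n=2$. In space, Reshetnyak~\cite{re} showed that $p(n,K)\ge c_n/(K-1)$ for $K$ near $1$, and Iwaniec and Martin~\cite{im} obtained $p(n,K)\ge n+c_n/K$, both with dimensional constants. The program of~\cite{im}, which rests on the norms of the Beurling--Ahlfors operators (recently computed in the plane~\cite{ag}), has the exponent $nK_O/(K_O-1)$ as its goal. The radial stretch shows that $K_O$ alone can give nothing better. This leaves a large gap in high dimensions. For fixed $K$, the number $nK/(K-1)$ grows like $n$, while~\eqref{upper} grows like $n^2$. For fixed $H$, the former corresponds to $J\in L^s_{loc}$ with $s-1$ exponentially small in $n$, while Gehring's conjecture predicts an $s$ independent of $n$.

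We prove that Gehring's formula is a lower bound for $p(n,K)$ once $K$ is replaced by $K^C$. Thus both predictions about the dimension are correct; to our knowledge, neither was known. For $n>C+1$, our exponent exceeds $nK/(K-1)$ for every $K$. The conjecture itself, which is the case $C=1$, is not proved here.

The harder range is that of small $\kappa$. There we use the idea of Slavin and Zatitskii~\cite{sz}: heat averages of a function of bounded oscillation form a continuous martingale in a non-convex domain, so a locally concave function on that domain obeys Jensen's inequality with no dimensional loss. To apply it, we need $j$ to be nearly constant on each ball outside a set of exponentially small relative measure. The argument runs as follows:
\begin{gather*}
\text{$f$ is additive up to $C\kappa$}\ \xRightarrow{\text{determinants}}\ 
\text{$j$ is constant up to $C\kappa$ in $L^{n-1}$ on balls}\\
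\xRightarrow{\text{heat martingale}}\ j\in L^{cn/\kappa}_{loc}.
\end{gather*}
For $\kappa$ bounded away from zero we combine another determinant identity with Lipschitz truncation. That tool goes back to~\cite{af}, and was applied to quasiregular maps in~\cite{fz}.

Section~\ref{defs} introduces the Bellman function and two extremal quantities. The results are stated in Section~\ref{main}. Section~\ref{balls} contains the estimates on balls, and Section~\ref{proofs} completes the proofs.

\section{Bellman function and extremal definitions}\label{defs}

For $s>0$ and $0<\sigma<\frac12$, let $\mathcal O(s,\sigma)$ consist of the measurable functions $u$ on $\rn$ with the following property: for each $z\in\mathbb R^{n+1}_+$ there is a number $c_z$ such that
$$
\one_{\{|u-c_z|>s\}}(z)<\sigma.
$$
This is a heat version of the John--Str\"omberg condition~\cite{st}. The corresponding domain is
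$$
\Omega_\sigma=\{x\in\mathbb R^2\colon 0\le x_1\le x_2\le1,\ \text{and } x_1<\sigma\text{ or }x_2>1-\sigma\}.
$$
On it we define
$$
U(x)=\begin{cases}\min\{0,\ \sigma x_2-(1-\sigma)x_1\},&x_1<\sigma,\\ 0,&x_1\ge\sigma.\end{cases}
$$
This function is locally concave on $\Omega_\sigma$ and vanishes at $(0,0)$, $(0,1)$, and $(1,1)$.

Let $\cF$ be the class of $K$-quasiconformal maps of $\rn$ onto itself. We call a map normalized if $f(0)=0$ and $|f(e_1)|=1$. Put
$$
S_f(x,y)=\log\frac{|f(x)-f(y)|}{|x-y|},\qquad \bar S_f(x,r)=\av{S_f(x,\cdot)}{\partial B(x,r)},
$$
and, for $0<\ve\le\frac12$,
\begin{align*}
\delta&=\sup\{S_f(x,y)-S_f(x,y')\colon f\in\cF,\ |x-y|=|x-y'|\},\\
\omega(\ve)&=\sup\{|S_f(x,y)-S_f(x',y)|\colon f\in\cF,\ |x-x'|\le\ve|x-y|\}.
\end{align*}
Both depend on $n$ and $K$, and $\delta$ is finite because maps in $\cF$ are uniformly quasisymmetric. Vuorinen~\cite{vu} and Seittenranta~\cite{se} bounded $\delta$ by functions of $K$ alone. We need a bound in terms of $\kappa$.

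\section{The main results}\label{main}

\begin{theorem}\label{th1}
There is an absolute constant $C$ such that for all $n\ge2$ and $K>1$,
$$
p(n,K)\ge\frac n{1-K^{-C/(n-1)}}.
$$
\end{theorem}

In view of~\eqref{upper}, $p(n,K)$ is therefore comparable to $n^2/\log K$ when $K\le e^n$. For maps of the whole space with small $\kappa$, the proof gives more.

\begin{theorem}\label{th2}
There is an absolute $\kappa_0>0$ such that, if $n\ge13$ and $\kappa\le\kappa_0$, then $\delta\le C\kappa$. Moreover, for every $f\in\cF$ and $z\in\mathbb R^{n+1}_+$ there is a number $b_z$ with
$$
\one_{\{|\log J-b_z|>\lambda\}}(z)\le2e^{-c\lambda/\kappa},\qquad\lambda\ge Cn\kappa.
$$
\end{theorem}

The map $\operatorname{diag}(e^\kappa,1,\dots,1)$ and the radial stretch show that the orders $\kappa$ and $1/\kappa$ cannot be improved. In the next two statements, $C$ is the constant of Theorem~\ref{th1}.

\begin{corollary}
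In every dimension, a quasiconformal map with linear dilatation at most $H$, $H>1$, has $J\in L^s_{loc}$ for $1\le s<H^C/(H^C-1)$.
\end{corollary}
\begin{proof}
Take $K=H^{n-1}$ in Theorem~\ref{th1}.
\end{proof}

\begin{corollary}
Let $f$ be $K$-quasiconformal in $G$, let $E\subset G$ have Hausdorff dimension $d>0$, and let $\beta=K^{C/(n-1)}$. Then
$$
\frac1\beta\Big(\frac1d-\frac1n\Big)\le\frac1{\dim f(E)}-\frac1n\le\beta\Big(\frac1d-\frac1n\Big).
$$
\end{corollary}
\begin{proof}
By~\cite{gv}, $\dim f(E)\le pd/(p-n+d)$ for $n<p<p(n,K)$. Apply this to $f$ and to $f^{-1}$.
\end{proof}

\section{Estimates on balls for nearly conformal maps}\label{balls}

In this section $\kappa\le\kappa_0\le\frac18$; the absolute constant $\kappa_0$ will be decreased finitely many times. For $f\in\cF$ and a fixed center $x$, let $L(r)$ and $l(r)$ be the maximum and minimum of $|f-f(x)|$ on $\partial B(x,r)$. Then $L\le e^\delta l$. For $r<R$, comparison of moduli of rings gives
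$$
\log\frac{L(R)}{l(r)}\ge e^{-\kappa}\log\frac Rr,\qquad\log\frac{l(R)}{L(r)}\le e^\kappa\log\frac Rr.
$$
Consequently,
\begin{equation}\label{ring}
|S_f(x,y)-S_f(x,y')|\le2\delta+2\kappa\Big|\log\frac{|x-y|}{|x-y'|}\Big|.
\end{equation}
Averaging over spheres removes most of the term $2\delta$.

\begin{lemma}\label{means}
If $f\in\cF$, $r<R$, and $T=\log(R/r)\ge16\delta$, then
$$
|\bar S_f(x,R)-\bar S_f(x,r)|\le\mathcal E(T):=2\kappa T+4\kappa+\frac{2\delta}{n-1}+4\delta e^{-T/2}.
$$
\end{lemma}
\begin{proof}
Assume that $x=f(x)=0$. Put $\mu(s)=\av{\log|f|}{\partial B_s}$ and $X=\mu(R)-\mu(r)$; we must estimate $X-T$. Integration along rays, H\"older's inequality, and a change of variables give
$$
X\le\int_r^R\Big\langle\frac{|Df|}{|f|}\Big\rangle_{\partial B_s}ds
\le\Big(K\log\frac{L(R)}{l(r)}\Big)^{\frac1n}T^{\frac{n-1}n}
\le\frac{X+2\delta}n+\frac{n-1}n\,e^\kappa T.
$$
Thus $X\le e^\kappa T+2\delta/(n-1)$, which is the required upper bound.

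For the lower bound, let $\alpha=e^{-\kappa}$. Consider the metric $w(|y|)|dy|$, where either $w=1$ or $w(t)=(1+t^2)^{-1}$. Let $W(s)$ be the radius for which $B_{W(s)}$ and $f(B_s)$ have equal volume in this metric. We write $V$ for $W$ in the Euclidean case and $V_*$ in the spherical case. For a.e.\ $s$, the isoperimetric inequality and the area formula on $\partial B_s$ yield
$$
(w(W)W)^{n-1}\le s^{n-1}\Big\langle\frac{w(|f|)^{n-1}J}{\ell(Df)}\Big\rangle_{\partial B_s}
\le K^{\frac1n}s^{n-1}\av{w(|f|)^nJ}{\partial B_s}^{\frac{n-1}n}.
$$
Since $s^{n-1}\av{w(|f|)^nJ}{\partial B_s}=w(W)^nW^{n-1}W'$, we obtain the classical monotonicity
\begin{equation}\label{mono}
sW'(s)\ge\alpha W(s).
\end{equation}

Next we claim that
\begin{equation}\label{muV}
\mu(r)\le\log V(r)+2\kappa.
\end{equation}
Rescale so that $r=V(r)=1$, and put $\phi(s)=\av J{\partial B_s}$. By~\eqref{mono}, $V(s)\le s^\alpha$ for $s\le1$, so integration by parts gives
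$$
\int_0^1\phi(s)s^{(n-1)(1-\alpha)}ds=\frac1n\int_0^1s^{-(n-1)\alpha}\,d(V^n)\le1.
$$
By H\"older's inequality,
$$
\av{|f|}{\partial B_1}\le K^{\frac1n}\int_0^1\phi^{\frac1n}ds\le K^{\frac1n}\Big(\int_0^1s^{\alpha-1}ds\Big)^{\frac{n-1}n}\le e^{2\kappa},
$$
and Jensen's inequality proves~\eqref{muV}.

Return to the given $r$ and $R$, and multiply $f$ by a constant so that $\mu(r)+\mu(R)=0$. By~\eqref{ring}, $X\ge\frac34T-2\delta\ge\frac T2+2\delta$. Hence $L=L(r)$ and $l=l(r)$ satisfy $L^2\le e^{2\delta-X}\le e^{-T/2}$. The sets $f(B_r)\setminus B_l$ and $B_{V_*(r)}\setminus B_l$ have the same spherical volume and lie in $\{l\le|y|\le L\}$. Therefore
$$
V(r)^n-l^n\le\Theta^n(V_*(r)^n-l^n),\qquad\Theta=\frac{1+L^2}{1+l^2},
$$
and so $V(r)\le\Theta V_*(r)$. As $\log\Theta\le L^2-l^2\le2\delta e^{-T/2}$, we get
$$
\mu(r)\le\log V_*(r)+2\kappa+2\delta e^{-T/2}.
$$
The inversion $\iota(y)=y/|y|^2$ is a spherical isometry. The same reasoning for $\iota\circ f\circ\iota$ at radius $1/R$ gives
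$$
-\mu(R)\le-\log V_*(R)+2\kappa+2\delta e^{-T/2}.
$$
Adding these and using~\eqref{mono} for $V_*$, we find $X\ge\alpha T-4\kappa-4\delta e^{-T/2}$.
\end{proof}

\begin{prop}\label{qs}
If $n\ge13$, then $\delta\le C_1\kappa$, and every normalized $f\in\cF$ satisfies
\begin{equation}\label{add}
\big||f(a)|-|a|\big|+|f(a+b)-f(a)-f(b)|\le C_1\kappa,\qquad|a|,|b|\le6.
\end{equation}
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{boot}
\delta\le C\big(\kappa T+\omega(4e^{-T/2})\big),\qquad T\ge\max\{10,16\delta\}.
\end{equation}
Let $\ve=e^{-T/2}$ and $f\in\cF$, and let $\nu=x-y$ be a unit vector. The M\"obius map $M\zeta=y+\iota(\nu+\zeta)$ satisfies $|M\zeta-x|/|M\zeta-y|=|\zeta|$. Choose a sense-reversing M\"obius map $N$ with $|Nw|=|w-f(x)|/|w-f(y)|$. Then $g=N\circ f\circ M\in\cF$, and
$$
S_g(0,\zeta)=S_f(M\zeta,x)-S_f(M\zeta,y).
$$
If $|\zeta|=\ve$, then $M\zeta$ is within $4\ve^2$ of $x+\zeta-2(\zeta\cdot\nu)\nu$. If $|\zeta|=1/\ve$, then $M\zeta$ is within $2\ve^2$ of $y+\ve^2\zeta$. Lemma~\ref{means} for $g$ therefore gives
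$$
|2S_f(x,y)-\bar S_f(x,\ve)-\bar S_f(y,\ve)|\le\mathcal E(T)+4\omega(4\ve).
$$
Apply the lemma to $f$ at $x$ and at $y$, and note that $\bar S_f(x,1/\ve)$ and $\bar S_f(y,1/\ve)$ differ by at most $2\omega(\ve)$. The result is
$$
2|S_f(x,y)-\bar S_f(x,1/\ve)|\le3\mathcal E(T)+6\omega(4\ve).
$$
This holds for all $y\in\partial B(x,1)$, so by scaling $\delta\le3\mathcal E(T)+6\omega(4\ve)$. The coefficient of $\delta$ in $3\mathcal E(T)$ is at most $\frac12+12e^{-5}<\frac35$, and~\eqref{boot} follows.

By~\eqref{ring}, if $|x-x'|\le\ve|x-y|$ with $\ve\le1$, then $|f(x)-f(x')|\le e^{2\delta}\ve^{3/4}|f(x)-f(y)|$. Hence $\omega(\ve)\le4e^{2\delta}\ve^{1/2}$ whenever $e^{2\delta}\ve^{1/2}\le\frac12$. Taking $T=16\delta+4\log(1/\kappa)$ in~\eqref{boot}, we get $\delta\le C\kappa(\delta+\log(1/\kappa))$. Thus $\Delta:=\delta+\kappa$ is as small as we wish, uniformly in $n$, if $\kappa_0$ is small.

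Now let $f$ be normalized and $|a|,|b|\le12$. Use~\eqref{ring} along the chain of pairs $(a,b)$, $(a,24e_1)$, $(0,24e_1)$, $(0,e_1)$. It gives $|S_f(a,b)|\le C\Delta(1+|\log|a-b||)$, whence
\begin{equation}\label{iso}
|f(a)-f(b)|=|a-b|+O(\Delta|a-b|^{1/2}),\qquad f(a)\cdot f(b)=a\cdot b+O(\Delta).
\end{equation}
We pass to additivity by a familiar argument for near-isometries; cf.~\cite{jo,ka}. For $|a|,|b|\le6$, the vector $f(a+b)-f(a)-f(b)$ has inner product $O(\Delta)$ with every point of $f(B_{12})$, and this set contains $B_1$. So~\eqref{add} holds with $C\Delta$ on the right.

By rescaling, $|f(2a)-2f(a)|\le C\Delta|f(a)|\le C\Delta|a|^{3/4}$ for $|a|\le1$. Given $0<|a|\le\frac12$, choose $k$ with $\frac12<2^k|a|\le1$. Telescoping gives $f(a)=2^{-k}f(2^ka)+O(\Delta|a|^{3/4})$. By~\eqref{iso}, $f(a)\cdot f(e_1)=a\cdot e_1+O(\Delta|a|^{3/4})$, and then
$$
|f(a)-f(e_1)|^2=|a-e_1|^2+O(\Delta|a|^{1/2}).
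$$
This shows that $\omega(\ve)\le C\Delta\ve^{1/2}$. With $T$ a large absolute constant, \eqref{boot} now reads $\delta\le C\kappa+\frac12\Delta$. Hence $\Delta\le C\kappa$.
\end{proof}

We will compare $f$ with its translates $f_h$ by integrating the Jacobian of $af_h-bf$, where $a-b$ is constant and $ab$ is a cutoff function. This Jacobian changes sign, but a combination of two or three such Jacobians is almost non-negative.

\begin{lemma}\label{alg}
Let $0<\ve\le10^{-6}$, $\tau=10^4\ve$, $0\le\chi\le1$, and $\rho>0$. Suppose that $|Y-\rho R|\le\ve\rho$ for some $R\in SO(n)$, and that $\xi,v_k\in\rn$ satisfy $|\xi|\le\ve$, $|v_k|\le1$. For $k=1,2,3$, define $a_k,b_k\ge0$ and $P_k$ by
$$
a_k-b_k=k\tau,\qquad a_kb_k=\chi^2,\qquad P_k=\det(a_kY-b_kI+\xi\otimes v_k).
$$
Let $Q=P_1+P_2+P_3$ for even $n$, and $Q=P_2-P_1$ for odd $n$. Then $Q\ge-(C\tau)^n$. If $\chi=1$ and $\rho\ge1$, then $Q\ge c^n\tau\rho(\rho-1)^{n-1}$.
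\end{lemma}
\begin{proof}
If $\chi\le\tau$ and $\rho\le1$, the three matrices have norm at most $6\tau$ and we are done. Exclude this case, and put
$$
d_k=a_k\rho-b_k,\qquad\eta=4\ve(1+\rho),\qquad Y_k=Y+a_k^{-1}\xi\otimes v_k.
$$
With $ab=\chi^2$ fixed, the derivative of $a\rho-b$ with respect to $a-b$ is $(a\rho+b)/(a+b)$. Here $a/(a+b)\ge\frac12$, and $b/(a+b)\ge\frac1{12}$ when $\chi\ge\tau$ and $a-b\le3\tau$. Therefore
\begin{equation}\label{gap}
d_{k+1}-d_k\ge\tau(1+\rho)/12\ge200\eta.
\end{equation}
Since $a_l\le\min\{2,3a_k\}$, we have $a_l|Y_k-\rho R|\le\eta$ for all $k,l$. Hence $\ell(a_lY_k-b_lI)\ge|d_l|-\eta$. Deforming $Y_l$ to $\rho R$ shows that
\begin{equation}\label{sign}
|d_l|>\eta\quad\Longrightarrow\quad\operatorname{sign}P_l=\operatorname{sign}d_l^n,\quad|P_l|\ge(|d_l|-\eta)^n.
\end{equation}

We claim that if $|d_l|\ge|d_k|+100\eta$, then
\begin{equation}\label{comp}
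|P_l|\ge\tfrac12|P_k|,\qquad\text{and for odd }n,\quad|P_l|\ge\frac{|d_l|-4\eta}{|d_k|+3\eta}\,|P_k|.
\end{equation}
Let $\beta=|Y_k-\rho R|$. Each complex eigenvalue $\zeta$ of $Y_k$ satisfies $\big||\zeta|-\rho\big|\le\beta$, and
$$
|a_m\zeta-b_m|^2=(a_m|\zeta|-b_m)^2+2\chi^2(|\zeta|-\operatorname{Re}\zeta).
$$
The last term does not depend on $m$, while $a_m|\zeta|-b_m$ is within $\eta$ of $d_m$. So $|a_l\zeta-b_l|\ge|a_k\zeta-b_k|$, and $|\det(a_lY_k-b_lI)|\ge|P_k|$. For odd $n$, some real eigenvalue has $|\zeta-\rho|\le3\beta$. Indeed, if $\beta<\rho$, then $\det Y_k>0$ and there is a positive eigenvalue; otherwise any real eigenvalue will do. This eigenvalue improves the last bound by the factor $(|d_l|-3\eta)/(|d_k|+3\eta)$. Finally, $a_l(Y_l-Y_k)$ has rank at most one and norm at most $4\ve\le\eta$, so
$$
|P_l|\ge\Big(1-\frac\eta{|d_l|-\eta}\Big)|\det(a_lY_k-b_lI)|.
$$
This proves~\eqref{comp}.

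Let $n$ be even. By~\eqref{sign}, $P_k<0$ is possible only if $|d_k|\le\eta$. In that case, by~\eqref{gap}--\eqref{comp}, each of the other two determinants is at least $\frac12|P_k|$. Let $n$ be odd. If $d_1\ge-\eta$, then $P_2\ge|P_1|$; if $d_2\le\eta$, then $-P_1\ge|P_2|$; otherwise $P_1<0<P_2$. In all these cases $Q\ge0$.

If $\chi=1$ and $\rho\ge1$, then $d_1\ge\rho-1+\tau\ge\tau\rho\ge1000\eta$, so all $P_k$ are positive and $P_1\ge(d_1/2)^n$. This suffices for even $n$. For odd $n$, \eqref{gap} and~\eqref{comp} give
$$
Q\ge P_1\,\frac{d_2-d_1-7\eta}{d_1+3\eta}\ge\frac{\tau\rho}{48d_1}\,P_1,
$$
and the conclusion follows again.
\end{proof}

\begin{prop}\label{local}
Let $n\ge13$ and let $f$ be $K$-quasiconformal in $G$. Each point of $G$ has a neighborhood in which every ball $B$ satisfies
\begin{equation}\label{loc}
\av{|j/m_B-1|^{n-1}}B\le(C_2\kappa)^{n-1}
\end{equation}
for some $m_B>0$. If $f\in\cF$, this holds for all balls.
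\end{prop}
\begin{proof}
For $B=B(x,r)$, consider the normalized map
$$
a\mapsto\frac{f(x+ra)-f(x)}{|f(x+re_1)-f(x)|}.
$$
As $x\to x_0\in G$ and $r\to0$, these maps form a normal family whose limits are normalized members of $\cF$ \cite[\S\S17, 19--21, 37]{va}. So for all balls in a small neighborhood of $x_0$ they satisfy~\eqref{add} with $\ve:=(2C_1+3)\kappa$ on the right. If $f\in\cF$, no restriction is needed. We may thus assume that $f$ itself satisfies this inequality and that $B=B_1$.

Take a smooth function $0\le\chi\le1$, supported in $B_3$ and equal to $1$ on $B_{3/2}$, with $|\nabla\chi|\le1$. Let $\tau=10^4\ve$ and $\gamma_k=(\chi^2+k^2\tau^2/4)^{1/2}$, so that $|\nabla\gamma_k|\le1$. For $|h|\le2$, define on $B_4$
$$
f_h(x)=f(x+h)-f(h),\qquad F_k=\Big(\gamma_k\circ f+\frac{k\tau}2\Big)f_h-\Big(\gamma_k\circ f-\frac{k\tau}2\Big)f.
$$
Then $F_k\in W^{1,n}(B_4)$ and $F_k=k\tau f_h$ near $\partial B_4$. Since $f(B_6)\subset B_7$,
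$$
0\le\int_{B_4}\det DF_k=(k\tau)^n\int_{B_4}J(x+h)\,dx\le(21\tau)^n|B_1|.
$$
At almost every $x$ we have $\det DF_k=P_kJ$, where $P_k$ is as in Lemma~\ref{alg} with the cutoff value $\chi(f(x))$ and
$$
Y=Df(x+h)Df(x)^{-1},\quad\rho=\frac{j(x+h)}{j(x)},\quad\xi=f_h(x)-f(x),\quad v_k=\nabla\gamma_k(f(x)).
$$
The hypothesis on $Y$ holds by polar decomposition, because its singular values lie in $[e^{-2\kappa}\rho,e^{2\kappa}\rho]$. Integrating the non-negative function $(Q+(C\tau)^n)J$ over $B_4$, we obtain
$$
\int_{B_1}j(x+h)\,\big(j(x+h)-j(x)\big)_+^{n-1}dx\le C^n\kappa^{n-1}|B_1|.
$$
Integration over $h\in B_2$ and symmetry give
\begin{equation}\label{double}
\frac1{|B_1|^2}\int_{B_1}\int_{B_1}\max\{j(x),j(y)\}\,|j(x)-j(y)|^{n-1}dx\,dy\le C^n\kappa^{n-1}.
\end{equation}
In particular, $\av{|j-\av jB|^n}B^{1/n}\le C\sqrt\kappa$. Also $\av{j^n}B^{1/n}\ge1-\ve$, since $f(B_1)\supset B_{1-\ve}$. Hence $\av jB\ge\frac12$ and $m_B:=\av{j^2}B/\av jB\ge\frac12$. Now~\eqref{loc} follows from~\eqref{double} by Jensen's inequality in $y$ for the probability measure proportional to $j(y)\,dy$.
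\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We derive the theorems from Proposition~\ref{local} and two lemmas, which are proved afterwards. The first is the transference of~\cite{sz}, adapted to the domain $\Omega_\sigma$.

\begin{lemma}\label{ito}
If $u\in\mathcal O(s,\sigma)$, then for all $z\in\mathbb R^{n+1}_+$ and integers $k\ge1$,
$$
\one_{\{|u-c_z|>(2k-1)s\}}(z)\le2\Big(\frac\sigma{1-\sigma}\Big)^k.
$$
\end{lemma}

\begin{lemma}\label{large}
For all $n\ge2$ and $K>1$, we have $p(n,K)\ge n+cnK^{-3/n}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th2}]
The bound on $\delta$ is in Proposition~\ref{qs}. Let $u=\log j$ and $s=2\cdot600^2C_2\kappa$; we may assume $s\le1$. By~\eqref{loc} and Chebyshev's inequality, with $c_B=\log m_B$,
\begin{equation}\label{cheb}
|\{x\in B\colon|u(x)-c_B|>s\}|\le600^{-n}|B|.
\end{equation}

Any function that satisfies~\eqref{cheb} on all balls, even with $200$ in place of $600$, belongs to $\mathcal O(s,e^{-2n})$. Indeed, for $z=(y,t)$ take $B=B(y,4\sqrt{2nt})$. The heat kernel has mass at most $2^{n/2}e^{-4n}\le e^{-3n}$ outside $B$. Since $|B_1|\le(2\pi e/n)^{n/2}$, the kernel is bounded by $7^n/|B|$. Thus
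$$
\one_{\{|u-c_B|>s\}}(z)\le e^{-3n}+(7/200)^n<e^{-2n}.
$$

For $\lambda\ge ns$, apply Lemma~\ref{ito} with the largest $k$ such that $(2k-1)s\le\lambda/n$. Then $k\ge\lambda/(3ns)$, and so
\begin{equation}\label{tail}
\one_{\{|nu-nc_z|>\lambda\}}(z)\le2e^{-nk}\le2e^{-\lambda/(3s)}.
\end{equation}
Since $nu=\log J$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
We first show that, after decreasing $\kappa_0$,
\begin{equation}\label{small}
p(n,K)\ge cn/\kappa,\qquad\kappa\le\kappa_0.
\end{equation}
For $n=2$ this follows from $p(2,K)=2K/(K-1)$ \cite{as}. For $3\le n\le12$ it follows from Reshetnyak's theorem~\cite{re}: there are $c_n>0$ and $K_n>1$ such that $p(n,K)\ge c_n/(K-1)$ for $K\le K_n$.

Let $n\ge13$ and fix a point of $G$. After a translation and a dilation, this point is the origin and $u=\log j$ satisfies~\eqref{cheb} for all $B\subset B_3$. Subtracting a constant from $u$, assume $c_{B_3}=0$. If $B\subset B'\subset B_3$ and the ratio of the radii is at most $2$, the two exceptional sets cannot cover $B$, so $|c_B-c_{B'}|\le2s$. Hence $|c_B|\le2s(1+\log_2(3/r))$ for every ball $B\subset B_3$ of radius $r$.

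Let $\phi(x)=\min\{1,2(1-|x|)_+\}$, and extend $\phi u$ by zero to $\rn$. Consider any ball $B=B(x,r)$ that meets $B_1$. If $r\ge1$, then $|\phi u|\le s$ outside a set of measure at most $600^{-n}|B_3|\le200^{-n}|B|$. If $r<1$, then $B\subset B_3$, and off the exceptional set of $B$,
$$
|\phi u-\phi(x)c_B|\le s+2r|c_B|\le12s.
$$
So $\phi u$ satisfies~\eqref{tail} with $12s$ in place of $s$. Therefore $j\in L^p(B_{1/2})$ for $0<p<n/(36s)$. As $|Df|\le e^\kappa j$, this proves~\eqref{small}.

It remains to combine the two ranges. Let $c$ be as in~\eqref{small} and $\kappa_1=\min\{\kappa_0,c/2\}$. We have $n/(1-e^{-C\kappa})=n+n/(e^{C\kappa}-1)$. For $\kappa\le\kappa_1$ and $C\ge2/c$, this is at most $cn/\kappa$. For $\kappa\ge\kappa_1$, it is below the bound of Lemma~\ref{large} if $C$ is large enough, since $K^{-3/n}\ge e^{-3\kappa}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ito}]
Fix $\lambda\in\mathbb R$, and let $E_1=\{u>\lambda+2s\}$, $E_2=\{u>\lambda\}$, and $x(z)=(\one_{E_1}(z),\one_{E_2}(z))$. If $x_1(z)\ge\sigma$, then $E_1$ meets the set $\{|u-c_z|\le s\}$. That set then lies in $E_2$, so $x_2(z)>1-\sigma$. Thus $x(z)\in\Omega_\sigma$ for every $z$.

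Jensen's inequality for $U$ states that $U(x(z))\ge0$. To prove it, let $z=(y,t_0)$ with $x_1(z)<\sigma$, and put $Z_t=(y+W_t,t_0-t/2)$, where $W$ is a standard Brownian motion. Then $x(Z_t)$, $0\le t<2t_0$, is a bounded continuous martingale whose limit has coordinates in $\{0,1\}$. Let $\pi$ be the probability that $x_1(Z_t)$ reaches $\sigma$, and stop when it does. On the remaining paths $x_1(Z_t)\to0$. Optional stopping gives $x_1(z)=\sigma\pi$ and $x_2(z)\ge(1-\sigma)\pi$, that is,
$$
x_1(z)\le\frac\sigma{1-\sigma}\,x_2(z).
$$
The condition $x_1(z)<\sigma$ holds whenever $\lambda\ge c_z-s$. Use the last inequality for $\lambda=c_z-s,\ c_z+s,\dots$, and then repeat the argument for $-u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{large}]
Let $F=\phi f$ with $0\le\phi\in C_c^\infty(G)$. In this proof $A=DF$, $j=|\det A|^{1/n}$, $\ell=\ell(A)$, and $\Lambda=3K^{1/n}$. Since $A-\phi Df$ is bounded, there is $t_0>0$ such that a.e.
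\begin{equation}\label{big}
|A|>t_0\quad\Longrightarrow\quad\det A>0,\quad j/\Lambda\le\ell\le|A|\le\Lambda j.
\end{equation}

Put $r=n/2$ and $m(x)=8\sup_{\rho>0}\av{|A|^r}{B(x,\rho)}^{1/r}$. Integration along rays gives $\av{|F-F(x)|^r}{B(x,\rho)}^{1/r}\le\rho\,m(x)/8$. Use this at $x$ and $y$ with $\rho=|x-y|$, and restrict both averages to the ball with diameter $[x,y]$. Since $2^{n/r}=4$,
$$
|F(x)-F(y)|\le\tfrac12\big(m(x)+m(y)\big)|x-y|.
$$
The set $O_t=\{m>t\}$ is open and bounded, and the Hardy--Littlewood inequality with constant $3^n$ gives
\begin{equation}\label{weak}
|O_t|\le C^nt^{-r}\int_{\{|A|>t/16\}}|A|^r.
\end{equation}
By Kirszbraun's theorem, there is a $t$-Lipschitz map $\Phi$ of $\rn$ that equals $F$ off $O_t$; then $D\Phi=A$ a.e.\ off $O_t$. Let $0<\theta<1$. The maps $F$ and $F-\theta\Phi$ have compact support, so their Jacobians have integral zero. It follows that
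$$
\int_{O_t}\det(A-\theta D\Phi)=(1-\theta)^n\int_{O_t}\det A.
$$

Let $t\ge t_0/\theta$. Where $\ell>\theta t$, the integrand on the left is at least $j^n(1-\theta t/\ell)^n$. Where $\ell\le\theta t$, its modulus is at most $(2\Lambda\theta t)^n$. This is clear if $|A|\le t_0$, and otherwise follows from the bound $j^n(1+\theta t/\ell)^n$ and~\eqref{big}. Up to a null set, $\{j>2\Lambda t\}\subset\{\ell>2t\}\subset O_t$. Dividing by $(1-\theta/2)^n$, we get
\begin{equation}\label{good}
\int_{\{j>2\Lambda t\}}j^n\le e^{-n\theta/2}\int_{O_t}j^n+(4\Lambda\theta t)^n|O_t|.
\end{equation}

Take $0<q\le n/\log\Lambda$. Write $j_T=\min\{j,T\}$, $m_T=\min\{m,T\}$, and $I_T=\int j^nj_T^q<\infty$. Below, $b$ denotes finite quantities independent of $T$. By~\eqref{weak} and~\eqref{big},
$$
\int m_T^{n+q}\le C^n\int|A|^n\min\{|A|,T\}^q\le(C_3\Lambda)^nI_T+b,
$$
with an absolute $C_3\ge1$. For $N\ge1$ we also have the pointwise inequality
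$$
j^nm_T^q\le N^qj^nj_T^q+N^{-n}m_T^{n+q},
$$
because $m_T>Nj_T$ forces $j=j_T<m_T/N$. Multiply~\eqref{good} by $qt^{q-1}$ and integrate over $t_0/\theta<t<T$ to obtain
$$
I_T\le(2\Lambda)^q\Big[e^{-n\theta/2}\Big(N^q+\Big(\frac{C_3\Lambda}N\Big)^n\Big)+\frac qn\,(4C_3\Lambda^2\theta)^n\Big]I_T+b.
$$
Now choose
$$
\theta=\frac1{8C_3\Lambda^2},\qquad N=\theta^{-2},\qquad q=\frac{n\theta}{8\log(2\Lambda N)}.
$$
Then $(2\Lambda N)^q=e^{n\theta/8}$ and $1+(C_3\Lambda/N)^n\le e^{n\theta/8}$. So the coefficient of $I_T$ on the right is at most
$$
e^{-n\theta/4}+\frac\theta8\,e^{n\theta/8}2^{-n}\le e^{-\theta/2}+\frac\theta8<1.
$$
Hence $I_T$ stays bounded as $T\to\infty$, and $A\in L^{n+q}$ by~\eqref{big}. Since $q\ge cn\Lambda^{-3}$, the lemma follows.
\end{proof}

\end{document}
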